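\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\pind}{\Delta_{\mathrm{pin}}}
\newcommand{\cP}{\mathcal{P}}

\title[Pinned distances and subfields]{Pinned distances and subfields in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an optimal lower bound for pinned distances that holds for planar sets of every size, over every field of odd characteristic. Suppose that $A$ determines a non-zero distance, and let $K_A$ be the field generated by the ratios of its distances. Then some point of $A$ determines $\gg\min\{|A|^{2/3},|K_A|\}$ distances to the other points. This removes the hypothesis $|A|\le p^{4/3}$ from a theorem of Murphy, Rudnev and Stevens.

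If $A$ lies on no curve of degree much smaller than $|A|^{1/2}$, for instance if $A=X\times X$, the exponent improves to $3/4$. Both exponents are best possible in every odd characteristic.

The proof uses no incidence theorem. We show that a set with too few pinned distances has an inseparable interpolating polynomial, and we recover the Frobenius map of a subfield from its derivatives.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Erd\H{o}s \cite{Erdos} asked how few distances $N$ points in the real plane can determine, and Guth and Katz \cite{GK} showed that there are always $\gg N/\log N$. In the pinned version of the problem, all the distances have to be measured from a single point of the set. There the record was long held by Katz and Tardos \cite{KT}; a recent preprint \cite{OAI} gives $N^{1-o(1)}$.

We study the pinned problem over a field $\F$ of odd characteristic $p$. For $x,y\in\F^2$ and a finite set $A\subset\F^2$, put
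\begin{gather*}
d(x,y):=(x_1-y_1)^2+(x_2-y_2)^2,\\
\Delta(A,b):=\{d(a,b)\colon a\in A\},\qquad \pind(A):=\max_{b\in A}|\Delta(A,b)|.
\end{gather*}
Two kinds of set have very few distances. All distances vanish on an isotropic line, and the plane over a finite subfield has only $|A|^{1/2}$ distances. The usual way to avoid the second example is to assume that $A$ is small in terms of $p$.

Under such an assumption, Bourgain, Katz and Tao \cite{BKT} were the first to beat the exponent $1/2$. Stevens and de Zeeuw \cite{SdZ} obtained $8/15$, and Lund and Petridis \cite{LP} obtained $20/37$. Our starting point is the following result, proved by combining bisector energy with a point-plane incidence bound.

\begin{thm}[Murphy--Rudnev--Stevens \cite{MRS}]\label{t:mrs}
Let $A\subset\F^2$ have at most a third of its points on any isotropic line. If $|A|\le p^{4/3}$, then $\pind(A)\gg|A|^{2/3}$.
\end{thm}

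Murphy, Petridis, Pham, Rudnev and Stevens \cite{MPPRS} weakened the first hypothesis to the existence of a non-zero distance. For $A\subseteq\F_p^2$ they also showed that $\pind(A)\gg p$ once $|A|\ge p^{5/4}$. For Cartesian products, Petridis \cite{Pet} proved that $\pind(X\times X)\gg|X|^{3/2}$ when $|X|\ll p^{2/3}$.

Stronger incidence theorems have since appeared. Lewko \cite{Lew} proved the Szemer\'edi--Trotter theorem over all fields, with an additional term depending on $p$; see also Miao and Xie \cite{MX}. New bounds for the unpinned problem followed in \cite{LQH} and in the work of Pham, Shen, Tran and Xue \cite{PSTX}, who obtain $|A|$ distances up to logarithmic factors when $|A|\le p$.

All of these results are limited by the characteristic. They give at most $p$ distances, so they say nothing about $\F_{3^n}$, for example. Much less is known beyond this limit. Hanson, Lund and Roche-Newton \cite{HLR} proved that $\pind(A)\gg q$ for $A\subseteq\F_q^2$ with $|A|\gg q^{4/3}$. For small sets $X\subset\F_q$ that do not concentrate on cosets of subfields, Koh, Lee, Pham and Shen \cite{KLPS} gained a small power over the trivial bound for the unpinned distances of $X\times X$.

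\subsection{Main Results}
Suppose that $A$ determines a non-zero distance. Let $K_A\subseteq\F$ be the subfield generated by the ratios of the non-zero distances of $A$; it may be infinite. All the distances lie in a dilate of $K_A$, so
\[
\pind(A)\le|K_A|.
\]
Our first result says that this is the only obstruction to the conclusion of Theorem~\ref{t:mrs}, whatever the size of $A$.

\begin{thm}\label{t:main}
Let $\F$ be a field of odd characteristic, and let $A\subset\F^2$ be a finite set that determines a non-zero distance. Then
\[
\pind(A)\gg\min\{|A|^{2/3},\,|K_A|\}.
\]
\end{thm}

Since $|K_A|\ge p$, this contains Theorem~\ref{t:mrs}. We deduce it from a stronger bound. Let $\omega(A)$ be the least degree of a non-zero polynomial vanishing on $A$. One always has $\omega(A)\ll|A|^{1/2}$, and this order of magnitude is attained by sets in general position.

\begin{thm}\label{t:omega}
Under the hypotheses of Theorem~\ref{t:main},
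\[
\pind(A)\gg\min\{|A|^{1/2}\omega(A)^{1/2},\,|K_A|\}.
\]
In particular, if $\omega(A)\gg|A|^{1/2}$, then $\pind(A)\gg\min\{|A|^{3/4},|K_A|\}$.
\end{thm}

Both exponents are optimal. In Appendix~\ref{s:examples} we give, for every odd $p$, arbitrarily large sets with $|K_A|>|A|$ and $\pind(A)=|A|^{2/3}$. We also give arbitrarily large Cartesian products with $|K_A|>|A|$, $\omega(A)=|A|^{1/2}$ and $\pind(A)\le|A|^{3/4}$.

We record two special cases. The first removes the size restriction from the theorem of Petridis.

\begin{cor}\label{c:product}
Let $X\subset\F$ be finite with $|X|\ge2$, and let $K$ be the field generated by the ratios of the non-zero elements of $X-X$. Then
\[
\pind(X\times X)\gg\min\{|X|^{3/2},|K|\}.
\]
\end{cor}

\begin{cor}\label{c:Fq}
Let $q$ be odd and let $A\subseteq\F_q^2$ with $|A|>q$. Then some point of $A$ determines $\gg\min\{|A|^{2/3},q\}$ distances. If $|A|>2q$, then at least half of the points of $A$ do.
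\end{cor}

Thus when $q$ is a square, $q$ points of $\F_q^2$ can have as few as $q^{1/2}$ distances, while $q+1$ points always have $\gg q^{2/3}$.

Two questions are left open. The examples attaining the exponent $2/3$ have many points on isotropic lines, and we have not been able to decide whether $3/4$ holds for all sets when $-1$ is not a square in $\F$. Also, all of our examples have $|A|\ge p^3$. For $|A|\le p$ one expects a nearly linear bound; our method does not reach it, and the incidence theorems above are better suited to that range.

\subsection{Discussion of techniques}
Suppose that $t=\pind(A)$ is much smaller than $(|A|\omega(A))^{1/2}$. About each pin, $A$ is covered by $t$ concentric circles. We interpolate these coverings, and obtain a polynomial $g(x,y)$ of degree $O(t)$ such that $g(a,y)=0$ for many $a\in A$ and \emph{all} $y$. It has small degree on each circle centred at $y$. By B\'ezout's theorem, the low order derivatives of $g$ in $y$ vanish identically. Hence $g$ is a polynomial in $x$ and $y^Q=(y_1^Q,y_2^Q)$, where $Q$ is a large power of $p$.

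This part of the argument is modelled on Lewko's proof \cite{Lew}, which interpolates with an extra variable and then compares the polynomial with its derivative. We combine it with the method of multiplicities \cite{DKSS}. In \cite{Lew} the degree is kept below $p$, so that the derivative cannot vanish. Our work lies in the case where it does.

As a polynomial in $y^Q$, the polynomial $g$ has small degree. Consequently, relations between its derivatives that hold at most pins hold everywhere. From the normals to the circles we obtain a rational map $\Psi$ of small degree with $\Psi(b^Q)=b$ for most pins $b$. We show that $\Psi$ is conformal, and deduce that a similarity takes $a^Q$ to $a$ for every $a\in A$. This forces $K_A\subseteq\F_Q$.

Locating a subfield through the largest power of $p$ dividing the exponents of a polynomial is familiar from the direction problem \cite{Redei,BBBSS}. Our count of the zeros of a lacunary polynomial in Claim~\ref{cl:nonzero} is in the spirit of R\'edei \cite{Redei} and of St\"ohr and Voloch \cite{SV}.

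\subsection*{Notation}
The expressions $U\ll V$, $V\gg U$ and $U=O(V)$ mean that $U\le CV$ for an absolute constant $C$. In particular, no constant depends on $p$. If $Q$ is a power of $p$, we write $a^Q=(a_1^Q,a_2^Q)$ and $B^Q=\{b^Q\colon b\in B\}$. Degree means total degree, unless a variable is specified.

\section{Preliminaries}

\subsection{Isotropic coordinates}
The quantities $\pind(A)$, $K_A$ and $\omega(A)$ are unchanged by extending the field, so we assume that $\F$ is algebraically closed. After the change of coordinates $x\mapsto(x_1+\sqrt{-1}\,x_2,\,x_1-\sqrt{-1}\,x_2)$, we have
\[
d(x,y)=(x_1-y_1)(x_2-y_2).
\]
We use these coordinates in the proof of Theorem~\ref{t:omega}. For $r\ne0$, the \emph{circle} $C(b,r)=\{x\colon d(x,b)=r\}$ is an irreducible conic, parametrised by
\[
\lambda\mapsto(b_1+\lambda,\,b_2+r/\lambda),\qquad\lambda\in\F^*.
\]
The points at distance zero from $b$ form two lines.

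From now on $A$ is a finite set that determines a non-zero distance, and
\[
N:=|A|,\qquad t:=\pind(A),\qquad\omega:=\omega(A).
\]

\subsection{Points on curves}

\begin{lem}\label{l:curve}
A non-zero polynomial of degree $\delta$ vanishes at no more than $2t\delta$ points of $A$.
\end{lem}

\begin{proof}
We may assume that the polynomial defines an irreducible curve $\Gamma$. Choose $b,b'\in A$ with $d(b,b')\ne0$, and suppose that $d(\cdot,b)$ and $d(\cdot,b')$ are both constant on $\Gamma$. Then so is $(b_2'-b_2)x_1+(b_1'-b_1)x_2$. Hence $\Gamma$ is a line parallel to neither axis, but $d(\cdot,b)$ is not constant on such a line.

So one of the two functions is non-constant on $\Gamma$. It takes at most $t$ values on $A$, and by B\'ezout's theorem it takes each value at most $2\delta$ times on $\Gamma$.
\end{proof}

Applying the lemma to a polynomial of degree $\omega$, and covering $A$ by $t$ conics, we find that
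\begin{equation}\label{e:omega}
N\le2t\omega\qquad\text{and}\qquad\omega\le2t.
\end{equation}

\subsection{Pins in general position}
The evaluations at points of $A$ span the dual of the space of polynomials of degree less than $\omega$. Choosing a basis among them, we fix a set $B\subseteq A$ with
\[
|B|=\binom{\omega+1}{2}
\]
on which no non-zero polynomial of degree less than $\omega$ vanishes. Since Frobenius is an automorphism of $\F$, every set $B^Q$ has the same property.

\begin{lem}\label{l:pins}
Let $h\in\F[y_1,y_2]$ be a non-zero polynomial of degree $\delta$, and let $Q\ge1$ be a power of $p$.
\begin{enumerate}
\item The polynomial $h$ vanishes at no more than $(2\delta/\omega)|B|$ points of $B^Q$.
\item If $h$ vanishes to order at least $m\ge1$ at every point of $B$, then $\delta\ge m\omega/2$.
\end{enumerate}
\end{lem}

Part (2) is the Waldschmidt--Skoda inequality. We prove it by the Frobenius argument used by Hochster and Huneke \cite{HH}.

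\begin{proof}
For (1) we may assume that $\delta<\omega$. A product $hh'$ with $\deg h'<\omega-\delta$ is determined by its values at those points of $B^Q$ where $h\ne0$. So there are at least $\binom{\omega-\delta+1}{2}$ such points. This leaves at most $\delta\omega\le(2\delta/\omega)|B|$ zeros.

For (2), let $q$ be a power of $p$, let $n=\lceil2q/m\rceil$, and write
\[
h^n=\sum_{0\le i,j<q}y_1^iy_2^j\,h_{ij}(y^q).
\]
At each $b\in B$ the polynomial $h^n$ vanishes to order at least $2q$, so it lies in the ideal $(y_1^q-b_1^q,\,y_2^q-b_2^q)$. The monomials $y_1^iy_2^j$ with $i,j<q$ are linearly independent modulo this ideal, so $h_{ij}(b^q)=0$ for all $i,j$. Some $h_{ij}$ is non-zero, and it must have degree at least $\omega$. Thus $n\delta\ge q\omega$, and we let $q\to\infty$.
\end{proof}

\subsection{Weights and a B\'ezout bound}
We work in $\F[x,y]=\F[x_1,x_2,y_1,y_2]$, thinking of $x$ as a point and of $y$ as a pin. Put
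\[
X_1:=x_1-y_1,\qquad X_2:=x_2-y_2,\qquad\rho:=X_1X_2=d(x,y).
\]
Give the monomial $X_1^iX_2^jy_1^ky_2^l$ the \emph{weight} $i-j$. The weights of a polynomial are those of the monomials in its expansion in $X_1,X_2,y_1,y_2$. Its \emph{width} is its largest weight minus its smallest. Width, like degree, is additive under multiplication.

Let $\cP(D,w)$ be the set of polynomials of degree at most $D$ whose weights lie in $[-w,w]$. For $h\in\F[x,y]$, let
\[
V(h):=\{a\in\F^2\colon h(a,y)=0\text{ in }\F[y]\}.
\]
Note that $V(hh')=V(h)\cup V(h')$.

\begin{lem}\label{l:bezout}
Let $g,h\in\cP(D,w)$, where $g$ is irreducible, $h\ne0$ and $\deg h<\deg g$. Then $|V(g)\cap V(h)|\le4Dw$.
\end{lem}

\begin{proof}
Let $K=\F(y_1,y_2)$. The polynomials $g$ and $h$ are coprime, and they remain so in the localisation $K[X_1^{\pm1},X_2]=K[X_1^{\pm1},\rho]$. We have $X_1^iX_2^j=X_1^{i-j}\rho^j$. After multiplying by suitable powers of $X_1$, we therefore obtain coprime elements of $K[X_1,\rho]$, of degree at most $2w$ in $X_1$ and at most $D$ in $\rho$. By B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$, they have at most $4Dw$ common zeros. Distinct points $a\in V(g)\cap V(h)$ give distinct common zeros $(a_1-y_1,d(a,y))\in K^2$.
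\end{proof}

\section{Auxiliary polynomials and Frobenius similarities}

The failure of the first bound in Theorem~\ref{t:omega} is measured by
\[
\Lambda:=N\omega/t^2.
\]
When we say that $\Lambda$ is \emph{large}, we mean that it exceeds a suitable absolute constant. That constant is chosen last, and no implied constant depends on it. By \eqref{e:omega},
\begin{equation}\label{e:large}
N/t\ge\Lambda/2\qquad\text{and}\qquad\omega\ge\Lambda/4.
\end{equation}

Given a power $Q$ of $p$, we introduce variables $z=(z_1,z_2)$ and $\zeta$, which stand for $y^Q$ and $\rho^Q$. For $H\in\F[x,z,\zeta]$ and $a\in\F^2$, define
\[
H[a](z):=H\bigl(a,z,d(a^Q,z)\bigr)\in\F[z].
\]
Then $H[a](y^Q)=H(a,y^Q,d(a,y)^Q)$. We write $H_{x_i}$, $H_{z_i}$ and $H_\zeta$ for the partial derivatives of $H$.

The first of our two technical results provides the auxiliary polynomial.

\begin{prop}\label{p:aux}
Suppose that $\Lambda$ is large. Then there are a set $A_0\subseteq A$, a power $Q$ of $p$, numbers $w,e\ge1$ and a polynomial $G\in\F[x,z,\zeta]$ with the following properties, where $\nu:=|A_0|/t$.
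\begin{enumerate}
\item We have $\Lambda w\ll\nu\ll Q\ll t$ and $eQ\ll\nu\omega/\Lambda$.
\item Every monomial $x_1^ix_2^jz_1^kz_2^l\zeta^\alpha$ of $G$ has $i,j\le w$ and $k+l+2\alpha\le e$.
\item For every $a\in A_0$ we have $G[a]=0$.
\item There is $\iota\in\{1,2\}$ such that $G_\zeta[a]\ne0$ and $G_{x_\iota}[a]\ne0$ for all but $O(|A_0|/\Lambda)$ points $a\in A_0$.
\end{enumerate}
\end{prop}

A \emph{$Q$-Frobenius similarity} is a map $\Phi\colon\F^2\to\F^2$ of the form
\[
\Phi(x)=(\alpha_1\tilde x_1+\beta_1,\ \alpha_2\tilde x_2+\beta_2),\qquad\alpha_1\alpha_2\ne0,
\]
where $\tilde x$ denotes either $(x_1^Q,x_2^Q)$ or $(x_2^Q,x_1^Q)$. It satisfies
\begin{equation}\label{e:sim}
d(\Phi(x),\Phi(y))=\alpha_1\alpha_2\,d(x,y)^Q.
\end{equation}
The second technical result extracts such a map from $G$.

\begin{prop}\label{p:frob}
Suppose that $\Lambda$ is large. Then, for some power $Q$ of $p$ with $1<Q\ll t$, there is a $Q$-Frobenius similarity that fixes more than $6t$ points of $A$.
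\end{prop}

The main results follow quickly.

\begin{proof}[Proof of Theorem~\ref{t:omega}]
If $\Lambda$ is not large, then $t\gg(N\omega)^{1/2}$. Otherwise let $\Phi$ be the map given by Proposition~\ref{p:frob}. We claim that it fixes all of $A$.

Suppose that $b\in A$ and $\Phi(b)\ne b$. By \eqref{e:sim}, a fixed point at distance $r$ from $b$ is at distance $\alpha_1\alpha_2r^Q$ from $\Phi(b)$. Subtracting the two equations shows that these fixed points are collinear. So for each $r\ne0$ there are at most two of them. By Lemma~\ref{l:curve}, at most $4t$ points of $A$ are at distance zero from $b$. Hence $\Phi$ fixes at most $6t$ points of $A$, a contradiction.

Every distance $r$ of $A$ therefore satisfies $r=\alpha_1\alpha_2r^Q$. It follows that the ratio of two non-zero distances lies in $\F_Q$, and so $|K_A|\le Q\ll t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $t^2\gg N\omega$, then \eqref{e:omega} gives $t^3\gg N^2$. So the result follows from Theorem~\ref{t:omega}.
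\end{proof}

For the corollaries we return to the original coordinates.

\begin{proof}[Proof of Corollary~\ref{c:product}]
We have $\omega(X\times X)=|X|$. After translating and dilating, we may assume that $0,1\in X$, so that $X$ generates $K$. For $u\in X$, the numbers $1$, $u^2$ and $(u-1)^2$ are distances, so $u\in K_{X\times X}$. Hence $K_{X\times X}=K$, and Theorem~\ref{t:omega} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:Fq}]
Since $|A|>q$, the set $A$ is not collinear. After translating, it contains $0$ and a basis $v_1,v_2$. A point $a\in A$ is determined by the two numbers
\[
2a\cdot v_i=d(a,0)+d(v_i,0)-d(a,v_i).
\]
In particular, $A$ has a non-zero distance $r$. These numbers lie in $rK_A$, so $|K_A|^2\ge|A|>q$. Thus $K_A=\F_q$, and Theorem~\ref{t:main} gives the first assertion. For the second, apply the first to the $\lceil|A|/2\rceil$ points $b\in A$ for which $|\Delta(A,b)|$ is smallest.
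\end{proof}

\section{Proof of Proposition~\ref{p:aux}}

\subsection{Interpolation}
Put $\tau:=400t$ and $m:=\lfloor6\tau/\omega\rfloor+1$. Since $\omega\le\tau$, we have $m\le7\tau/\omega$. Consider polynomials of the form
\begin{equation}\label{e:f}
f(x,y)=\sum_{i=0}^m\sum_{j=0}^\tau c_{ij}(y)\,x_1^i\rho^j,\qquad\deg c_{ij}\le\tau.
\end{equation}
They have width at most $m$ and degree at most $m+3\tau\le10\tau$.

\begin{lem}\label{l:interp}
There is a non-zero polynomial $f$ of the form \eqref{e:f} with $A\subseteq V(f)$.
\end{lem}

\begin{proof}
Since $x_1,\rho,y_1,y_2$ are algebraically independent, the polynomials \eqref{e:f} form a space of dimension
\[
(m+1)(\tau+1)\binom{\tau+2}{2}>200\,t\tau^2(m+1).
\]
Fix $b\in B$ and $r\in\Delta(A,b)$, and expand $f(x,b+\eta)$ in powers of $\eta=(\eta_1,\eta_2)$, using
\[
d(x,b+\eta)=d(x,b)-\eta_1(x_2-b_2)-\eta_2(x_1-b_1)+\eta_1\eta_2.
\]
Modulo $d(x,b)-r$, the coefficient of a monomial in $\eta$ of degree less than $m$ is congruent to a polynomial in $x$ of degree at most $2m$. The classes of such polynomials form a space of dimension $4m+1$.

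We require all of these coefficients to be divisible by $d(x,b)-r$, for all $b$ and $r$. The number of linear conditions is at most
\[
|B|\,t\binom{m+1}{2}(4m+1)\le4t\omega^2m^2(m+1)\le196\,t\tau^2(m+1),
\]
so there is a solution $f\ne0$.

Let $a\in A$. Taking $r=d(a,b)$, we see that $f(a,y)$ vanishes to order at least $m$ at every $b\in B$. Its degree is at most $3\tau<m\omega/2$, so it is zero by Lemma~\ref{l:pins}(2).
\end{proof}

The sets $V(g)$, as $g$ runs over the irreducible factors of $f$, cover $A$. The degrees of these factors sum to at most $10\tau$, and their widths sum to at most $m$. So some irreducible factor $g$, of degree $D$ and width $w$, has the property that $A_0:=A\cap V(g)$ satisfies
\begin{equation}\label{e:share}
|A_0|\ge\frac N2\left(\frac{D}{10\tau}+\frac wm\right).
\end{equation}
With $\nu=|A_0|/t$, we obtain
\begin{equation}\label{e:param}
D\ll t,\qquad D\ll\frac{\nu\omega}{\Lambda},\qquad w\ll\frac\nu\Lambda,\qquad Dw\ll\frac{|A_0|}{\Lambda}.
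\end{equation}
Also $|A_0|\ge2$, by \eqref{e:share} and \eqref{e:large}.

Since $V(X_1)$ and $V(X_2)$ are empty, $g$ is divisible by neither $X_1$ nor $X_2$. So it has a weight that is at most $0$ and a weight that is at least $0$, and hence $g\in\cP(D,w)$.

Moreover $w\ge1$. Otherwise $g$ would be a polynomial in $y$ and $\rho$, and so would be divisible by $\rho-d(a,y)$ for every $a\in A_0$. This is impossible, since $g$ is irreducible and $|A_0|\ge2$.

\subsection{Inseparability}
The polynomial $g$ involves $y$. Indeed, if $g\in\F[x]$, then $w=\deg_{x_1}g+\deg_{x_2}g\ge D$. Lemma~\ref{l:curve} would then give $\nu\le2w$, contrary to \eqref{e:param}. We may therefore define $Q\ge1$ to be the largest power of $p$ such that $g\in\F[x,y^Q]$. Clearly $Q\le D\ll t$.

\begin{lem}\label{l:Q}
We have $Q\gg\nu$. In particular, $Q>2w$.
\end{lem}

\begin{proof}
By the maximality of $Q$, the derivative $h$ of $g$ with respect to one of the variables $y_i^Q$ is non-zero. We have $\deg h<D$ and $A_0\subseteq V(h)$.

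We can also describe $h$ as the coefficient of $\eta^Q$ after the substitution $y_i\mapsto y_i+\eta$, $X_i\mapsto X_i-\eta$ in $g$. This shows that $h\in\cP(D,w+Q)$. By Lemma~\ref{l:bezout},
\[
|A_0|\le4D(w+Q).
\]
By \eqref{e:param} the term $4Dw$ is at most $|A_0|/2$. Hence $Q\gg|A_0|/D\gg\nu\gg\Lambda w$.
\end{proof}

The ring $\F[x,y^Q]$ has a basis consisting of the homogeneous polynomials
\begin{equation}\label{e:basis}
x_1^ix_2^j\,X_1^{\alpha Q}X_2^{\beta Q}\,y_1^{kQ}y_2^{lQ},\qquad0\le i,j<Q,\quad\alpha,\beta,k,l\ge0.
\end{equation}
The part of \eqref{e:basis} of largest weight is the monomial $X_1^{i+\alpha Q}X_2^{\beta Q}y_1^{kQ}y_2^{j+lQ}$, and distinct basis elements give distinct monomials. So there is no cancellation in the largest weight of a linear combination of basis elements. The same holds for the smallest weight. Since $g\in\cP(D,w)$, every basis element that occurs in $g$ satisfies
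\[
i+(\alpha-\beta)Q\le w\qquad\text{and}\qquad j+(\beta-\alpha)Q\le w.
\]
As $w<Q$, this forces $\alpha=\beta$ and $i,j\le w$. Therefore
\[
g=G(x,y^Q,\rho^Q),
\]
where every monomial $x_1^ix_2^jz_1^kz_2^l\zeta^\alpha$ of $G$ has $i,j\le w$ and $i+j+Q(k+l+2\alpha)\le D$. Put $e:=D/Q\ge1$. Together with \eqref{e:param} and Lemma~\ref{l:Q}, this proves parts (1), (2) and (3) of the proposition.

\subsection{Non-vanishing of derivatives}
Let $H\ne0$ be a first partial derivative of $G$. Then $H(x,y^Q,\rho^Q)$ belongs to $\cP(D-1,w)$, and it is non-zero because the polynomials \eqref{e:basis} are linearly independent. By Lemma~\ref{l:bezout},
\begin{equation}\label{e:few}
|\{a\in A_0\colon H[a]=0\}|\le4Dw\ll|A_0|/\Lambda.
\end{equation}
To prove part (4), it remains to show that $G_\zeta\ne0$ and that $G_{x_\iota}\ne0$ for some $\iota$.

Differentiating $G[a]=0$ with respect to $z$ gives, for every $a\in A_0$,
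\begin{equation}\label{e:grad}
G_{z_1}[a]=(a_2^Q-z_2)\,G_\zeta[a],\qquad G_{z_2}[a]=(a_1^Q-z_1)\,G_\zeta[a].
\end{equation}
If $G_\zeta=0$, then \eqref{e:grad} and \eqref{e:few} show that $G_{z_1}=G_{z_2}=0$ as well. Then $g\in\F[x,y^{pQ}]$, contrary to the choice of $Q$. If $G_{x_1}=G_{x_2}=0$, then $g\in\F[x^p,y^p]$, since $Q>1$. This makes $g$ a $p$-th power, contrary to its irreducibility. The proposition is proved. \qed

\section{Proof of Proposition~\ref{p:frob}}

Take $A_0,Q,w,e,G,\iota$ and $\nu$ from Proposition~\ref{p:aux}. By part (1) of that proposition, $e\ll\omega/\Lambda$ and $Q>2w$. We will repeatedly use the following case of Lemma~\ref{l:pins}(1):
\begin{equation}\label{e:transfer}
\text{a polynomial of degree less than $\omega/4$ that vanishes on half of $B^Q$ is zero.}
\end{equation}
Since $\Lambda$ is large, this applies to polynomials of degree $O(e)$.

\subsection{Restriction to circles}
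Call a pair $(a,b)\in A_0\times B$ \emph{good} if
\begin{itemize}
\item $r=d(a,b)$ is non-zero;
\item the circle $C(b,r)$ contains more than $4w$ points of $A_0$;
\item $G_\zeta[a](b^Q)\ne0$ and $G_{x_\iota}[a](b^Q)\ne0$.
\end{itemize}
For each $b$, the first condition excludes at most $4t$ points $a$, and the second excludes at most $4wt$ more. The polynomials in the third condition have degree at most $e$. So by Proposition~\ref{p:aux}(4) and Lemma~\ref{l:pins}(1), it excludes a proportion $O(1/\Lambda+e/\omega)$ of the pairs. Altogether, the proportion of pairs that are not good is $O(1/\Lambda)$.

Let $(a,b)$ be good, and let $C=C(b,r)$ be the circle through $a$. If $H$ is $G$ or one of its first partial derivatives, put
\[
H^C(\lambda):=H(b_1+\lambda,\,b_2+r/\lambda,\,b^Q,\,r^Q).
\]
This is a Laurent polynomial with exponents in $[-w,w]$. For every $a'\in C$ we have $H^C(a_1'-b_1)=H[a'](b^Q)$. We claim that
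\begin{equation}\label{e:circle}
G^C=0\qquad\text{and}\qquad G_{z_1}^C\,G_{z_2}^C=r^Q\,(G_\zeta^C)^2.
\end{equation}
Indeed, by Proposition~\ref{p:aux}(3) and \eqref{e:grad}, both equations hold at every point of $A_0\cap C$. There are more than $4w$ such points, and all exponents lie in $[-2w,2w]$.

Define rational functions of $\lambda$, depending only on $C$, by
\[
\psi_1:=G_{z_2}^C/G_\zeta^C,\qquad\psi_2:=G_{z_1}^C/G_\zeta^C.
\]
They are regular at $a_1-b_1$, and by \eqref{e:circle} and \eqref{e:grad},
\begin{equation}\label{e:psi}
\psi_1\psi_2=r^Q,\qquad\psi_i(a_1-b_1)=(a_i-b_i)^Q.
\end{equation}
Finally, differentiating $G^C=0$ at $\lambda=a_1-b_1$ gives
\begin{equation}\label{e:normal}
\bigl(G_{x_1}[a](b^Q),\,G_{x_2}[a](b^Q)\bigr)=\kappa\,(a_2-b_2,\,a_1-b_1)
\end{equation}
for some $\kappa\in\F$. Since the pair is good, $\kappa\ne0$.

\subsection{Recovering a pin from its Frobenius image}
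For $a\in A_0$, consider the following linear equation in the unknown $y$, with coefficients in $\F[z]$:
\begin{equation}\label{e:line}
(a_1-y_1)\,G_{x_1}[a](z)=(a_2-y_2)\,G_{x_2}[a](z).
\end{equation}
If $(a,b)$ is good, then by \eqref{e:normal} its specialisation at $z=b^Q$ defines the line through $a$ and $b$.

By averaging, there are two distinct points of $A_0$, each of which forms a good pair with all but $O(|B|/\Lambda)$ points of $B$. Let $B_1$ consist of those $b\in B$ that form good pairs with both points and are not collinear with them. By Lemma~\ref{l:pins}(1) and \eqref{e:large}, $|B\setminus B_1|\ll|B|/\Lambda$.

For $b\in B_1$, the two equations \eqref{e:line} given by these points specialise to distinct lines through $b$. Solving the equations by Cramer's rule, we obtain a rational map
\[
\Psi=(\Psi_1,\Psi_2)=(P_1/P_0,\,P_2/P_0),\qquad P_i\in\F[z],\quad\deg P_i\le2e,
\]
such that
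\[
P_0(b^Q)\ne0\quad\text{and}\quad\Psi(b^Q)=b\qquad\text{for all }b\in B_1.
\]
Let $L=(L_{li})$ be its Jacobian matrix, where $L_{li}=\partial\Psi_l/\partial z_i\in\F(z)$. Each $P_0^2L_{li}$ is a polynomial of degree at most $4e$.

Let $A_1$ be the set of $a\in A_0$ that form good pairs with at least $|B|/2$ points of $B_1$. Then $|A_0\setminus A_1|\ll|A_0|/\Lambda$, so
\begin{equation}\label{e:A1}
|A_1|\ge\nu t/2>6t.
\end{equation}
By Lemma~\ref{l:curve}, the set $A_1$ is not contained in a union of two lines.

Call a pair \emph{regular} if it is good and lies in $A_1\times B_1$. Call a circle centred at $b$ \emph{rich} if it contains at least $\nu/2$ points $a$ for which $(a,b)$ is regular. All but a proportion $O(1/\Lambda)$ of the pairs in $A_0\times B$ are regular. So at least three quarters of the points $b\in B$ belong to at least $\nu t/2$ regular pairs. Since $|\Delta(A,b)|\le t$, each such $b$ is the centre of a rich circle.

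\subsection{Moving the pin}
Fix $a\in A_1$, and let $s$ be a new variable. The circle through $a$ with centre $\Psi(z)$ is parametrised by
\[
\gamma(z,s):=\Bigl(a_1+s\,\bigl(a_1-\Psi_1(z)\bigr),\ \ a_2-\frac{s}{1+s}\bigl(a_2-\Psi_2(z)\bigr)\Bigr).
\]
Put $J:=\lfloor\omega/(16e)\rfloor$. Then $J\ge1$, and Proposition~\ref{p:aux}(1) gives
\begin{equation}\label{e:J}
\nu J\gg\nu\omega/e\gg\Lambda Q.
\end{equation}

\begin{claim}\label{cl:jets}
In $\F(z)[[s]]$ we have $G\bigl(\gamma(z,s),z,d(a^Q,z)\bigr)\equiv0\pmod{s^{J+1}}$.
\end{claim}

\begin{proof}
Expand $G$ in powers of $x-a$. This shows that the coefficient of $s^j$, multiplied by $P_0^j$, is a polynomial in $z$ of degree at most $(2j+1)e$. For $j\le J$ this is less than $\omega/4$.

If $(a,b)$ is regular and $C=C(b,d(a,b))$, then setting $z=b^Q$ turns the whole series into $G^C((1+s)(a_1-b_1))$, which is zero by \eqref{e:circle}. There are at least $|B|/2$ such $b$, so \eqref{e:transfer} applies.
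\end{proof}

Let $(a,b)$ be regular, let $C=C(b,d(a,b))$, and let $\{i,j\}=\{1,2\}$. Differentiate the congruence of Claim~\ref{cl:jets} with respect to $z_i$, and then set $z=b^Q$. Writing $\lambda=(1+s)(a_1-b_1)$, we obtain
\begin{multline}\label{e:key}
G_{z_i}^C(\lambda)-(a_j-b_j)^Q\,G_\zeta^C(\lambda)\\
\equiv s\,L_{1i}(b^Q)\,G_{x_1}^C(\lambda)-\frac{s}{1+s}\,L_{2i}(b^Q)\,G_{x_2}^C(\lambda)\pmod{s^{J+1}}.
\end{multline}
We use this twice: first to full order, and then to first order.

\begin{claim}\label{cl:nonzero}
The matrix $L$ is not zero.
\end{claim}

\begin{proof}
Let $C$ be a rich circle with centre $b$, and consider the Laurent polynomial
\[
\Theta(\lambda):=\lambda^Q\,G_\zeta^C(\lambda)-G_{z_2}^C(\lambda).
\]
It is non-zero, because $G_\zeta^C\ne0$ and $Q>2w$. Its exponents lie in $[-w,Q+w]$, so it has fewer than $2Q$ zeros in $\F^*$, counted with multiplicity.

Suppose that $L=0$, and let $a\in C$ with $(a,b)$ regular. In \eqref{e:key} we have $\lambda^Q=(a_1-b_1)^Q(1+s^Q)$. Taking $i=2$, we see that $\Theta$ vanishes to order at least $\min\{J,Q\}$ at $a_1-b_1$. Hence $\frac\nu2\min\{J,Q\}<2Q$. This is impossible, by \eqref{e:J} and the bound $\nu\gg\Lambda$.
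\end{proof}

\begin{claim}\label{cl:parallel}
For every $a\in A_1$, the following identity holds in $\F(z)$:
\begin{equation}\label{e:wedge}
\sum_{i=1}^2(a_i^Q-z_i)\bigl(L_{1i}\,(a_2-\Psi_2)-L_{2i}\,(a_1-\Psi_1)\bigr)=0.
\end{equation}
Moreover, $\det L\ne0$.
\end{claim}

In other words, $L$ takes the direction of $a^Q-z$ to the direction of $a-\Psi(z)$.

\begin{proof}
Let $(a,b)$ be regular. Divide \eqref{e:key} by $G_\zeta^C(\lambda)$ and compare the coefficients of $s$. Using \eqref{e:normal}, we get
\[
(a_1-b_1)\,\psi_j'(a_1-b_1)=\frac{\kappa}{G_\zeta[a](b^Q)}\bigl(L_{1i}(b^Q)(a_2-b_2)-L_{2i}(b^Q)(a_1-b_1)\bigr).
\]
Since $\psi_1\psi_2$ is constant, $\psi_1\psi_2'+\psi_2\psi_1'=0$. Evaluate this at $a_1-b_1$, using \eqref{e:psi} and the last display. As $\kappa\ne0$, the result is \eqref{e:wedge} at $z=b^Q$. After multiplication by $P_0^3$, the left-hand side of \eqref{e:wedge} is a polynomial of degree $O(e)$, so it is zero by \eqref{e:transfer}.

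Suppose that $\det L=0$. By Claim~\ref{cl:nonzero}, we can specialise $z$ to a point of $\F^2$ at which $P_0\ne0$ and $L$ has rank one, say $L_{li}=u_lv_i$. Then \eqref{e:wedge} becomes
\[
\bigl(v_1(a_1^Q-z_1)+v_2(a_2^Q-z_2)\bigr)\bigl(u_1(a_2-\Psi_2)-u_2(a_1-\Psi_1)\bigr)=0.
\]
The first factor is the $Q$-th power of a non-constant affine function of $a$, and the second is a non-constant affine function. So $A_1$ lies on two lines, a contradiction.
\end{proof}

\subsection{Conformality}

\begin{claim}\label{cl:conformal}
The matrix $L$ is diagonal or antidiagonal.
\end{claim}

\begin{proof}
The polynomial $P_0^4\det L$ is non-zero and has degree $O(e)$. By Lemma~\ref{l:pins}(1), at least half of the points $b\in B$ therefore have the following two properties: $b$ is the centre of a rich circle $C=C(b,r)$, and the matrix $M:=L(b^Q)$ is invertible. Fix such a point $b$.

By \eqref{e:wedge} and \eqref{e:psi}, the equation
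\[
\psi_1(\lambda)\,(M_{11}r/\lambda-M_{21}\lambda)+\psi_2(\lambda)\,(M_{12}r/\lambda-M_{22}\lambda)=0
\]
holds for at least $\nu/2>2w+2$ values of $\lambda$. After multiplication by $G_\zeta^C$, the left-hand side is a Laurent polynomial with exponents in $[-w-1,w+1]$. So the equation holds identically. Multiplying it by $\lambda\psi_1$ gives
\[
\psi_1^2\,(M_{11}r-M_{21}\lambda^2)=-r^Q\,(M_{12}r-M_{22}\lambda^2).
\]
Since $M$ is invertible, the two polynomials in brackets are non-zero and coprime. Their ratio is a square in $\F(\lambda)$, so neither has a simple root. As $p$ is odd, it follows that $M_{11}M_{21}=M_{12}M_{22}=0$.

By \eqref{e:transfer}, we conclude that $L_{11}L_{21}=L_{12}L_{22}=0$ in $\F(z)$. The claim follows, since $\det L\ne0$.
\end{proof}

We can now construct the Frobenius similarity. If $L$ is diagonal, put $\tilde a=(a_1^Q,a_2^Q)$. If it is antidiagonal, put $\tilde a=(a_2^Q,a_1^Q)$ and interchange the names of $z_1$ and $z_2$. In both cases we then have
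\[
\frac{\partial\Psi_1}{\partial z_2}=\frac{\partial\Psi_2}{\partial z_1}=0,\qquad\Psi_i':=\frac{\partial\Psi_i}{\partial z_i}\ne0.
\]
For $a\in A_1$, the identity \eqref{e:wedge} now reads
\[
\frac{a_1-\Psi_1}{(\tilde a_1-z_1)\Psi_1'}=\frac{a_2-\Psi_2}{(\tilde a_2-z_2)\Psi_2'}.
\]
Denote this non-zero rational function by $\mu_a$. The left-hand side is annihilated by $\partial/\partial z_2$ and the right-hand side by $\partial/\partial z_1$, so both partial derivatives of $\mu_a$ vanish.

Differentiate the equation $a_i-\Psi_i=\mu_a(\tilde a_i-z_i)\Psi_i'$ with respect to $z_i$. Writing $\Psi_i''=\partial\Psi_i'/\partial z_i$, we obtain
\[
1-\frac1{\mu_a}=\frac{\Psi_1''}{\Psi_1'}\,(\tilde a_1-z_1)=\frac{\Psi_2''}{\Psi_2'}\,(\tilde a_2-z_2).
\]
The second equality is an affine relation over $\F(z)$ satisfied by all the points $\tilde a$ with $a\in A_1$. These points are not collinear, because $A_1$ is not. Hence $\Psi_1''=\Psi_2''=0$, and $\mu_a=1$ for every $a\in A_1$. That is,
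\[
a_i=\Psi_i'\,\tilde a_i+(\Psi_i-z_i\Psi_i')\qquad(a\in A_1,\ i=1,2).
\]
Specialise $z$ to a point of $\F^2$ at which $P_0$, $\Psi_1'$ and $\Psi_2'$ are non-zero. We obtain a $Q$-Frobenius similarity that fixes every point of $A_1$. In view of \eqref{e:A1}, this proves the proposition. \qed

\appendix

\section{Sharpness examples}\label{s:examples}

The examples are built from vector spaces over a subfield. Murphy and Petridis \cite{MP} used such spaces to obstruct the Erd\H{o}s--Falconer problem, and the second example below is a variant of their construction.

Let $Q>1$ be a power of $p$. Let $T$ have degree at least $5$ over $\F_Q$, or be transcendental, and put
\[
\F:=\F_Q(T),\qquad U:=\F_Q+\F_QT.
\]

\subsection*{The exponent $2/3$}
Take $Q\equiv1\bmod4$, so that isotropic coordinates are defined over $\F$. In these coordinates, let $A=U\times\F_Q$. The set of distances from any point of $A$ is $U\cdot\F_Q=U$. It contains $1$ and $T$, so $K_A=\F$. Thus
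\[
|A|=Q^3,\qquad\omega(A)=Q,\qquad\pind(A)=Q^2,\qquad|K_A|\ge Q^5.
\]
So $\pind(A)=|A|^{2/3}=|A|^{1/2}\omega(A)^{1/2}$, and both Theorem~\ref{t:main} and Theorem~\ref{t:omega} are attained.

\subsection*{The exponent $3/4$}
In the original coordinates, let $A=U\times U$. Every distance lies in $\F_Q+\F_QT+\F_QT^2$, and $K_A=\F$ by the proof of Corollary~\ref{c:product}. Thus
\[
|A|=Q^4,\qquad\omega(A)=Q^2,\qquad\pind(A)\le Q^3,\qquad|K_A|\ge Q^5.
\]
So Corollary~\ref{c:product} and the last assertion of Theorem~\ref{t:omega} are sharp up to the implied constants. If $Q\equiv3\bmod4$ and $T$ has degree $5$, then $-1$ is not a square in $\F$. Hence the exponent $3/4$ cannot be exceeded even in planes with no isotropic lines.

\end{document}
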